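\documentclass{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{AI}{AI usage disclosure}

\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Length}{Length}

\title[Topping's diameter conjecture in higher dimensions]{Topping's diameter conjecture in higher dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A07 (primary), 53A10, 53C42 (secondary)}
\keywords{Mean curvature, diameter, mean width, higher codimension, minimal surfaces}

\begin{document}
\begin{abstract}
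We prove a sharp mean-width estimate for compact connected immersed submanifolds of Euclidean space, in every dimension and codimension and with or without boundary, and we classify the equality cases. For surfaces, it yields Topping's sharp diameter bound and Miura's length--diameter conjecture in all codimensions. We also find the best constant in the bound for the extrinsic diameter of a closed $m$-dimensional submanifold by $\int|\mathbf H|^{m-1}$ in two cases. Long cylinders are optimal for $m\leq4$ in every codimension, whereas a convex spindle is optimal among hypersurfaces for $m\geq5$.
\end{abstract}

\maketitle

\section{Introduction}

Topping's diameter conjecture \cite{Topping1998}, posed in 1998, is the inequality
\begin{equation}\label{eq:conjecture}
\diam(f(\Sigma))<\frac1\pi\int_\Sigma|\mathbf H_f|\,d\mu_f
\end{equation}
for immersions $f$ of a closed connected surface $\Sigma$ into $\R^3$. It was recently proved for embeddings by Topping \cite{Topping2026} and for immersions by Miura \cite{Miura2026}, in both cases through a mean-width estimate that also allows boundary. Here we extend that estimate to all dimensions and codimensions.

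In what follows, $\Sigma$ is a smooth compact connected manifold of dimension $m\geq2$, and $f:\Sigma\to\R^n$ is a smooth immersion with induced measure $d\mu_f$. The mean curvature vector is $\mathbf H_f\coloneqq\frac1m\Delta f$, which has length one on the unit sphere. The corresponding objects for $f|_{\partial\Sigma}:\partial\Sigma\to\R^n$ are denoted by $d\mu_\partial$ and $\mathbf H_\partial$, with the convention $|\mathbf H_\partial|^0=1$. All diameters are extrinsic, and $\omega_d$ is the volume of the unit ball in $\R^d$. For a nonempty compact set $X\subset\R^n$, put
\[
\V(X)\coloneqq\frac1{2\omega_{n-1}}\int_{\Sph^{n-1}}W_X(e)\,d\HH^{n-1}(e),
\qquad W_X(e)\coloneqq\max_{x,y\in X}\langle x-y,e\rangle.
\]
This multiple of the mean width is the first intrinsic volume of the convex hull of $X$. It does not depend on the ambient dimension, and it assigns to a segment its length.

Our first theorem bounds $\V$ by mean curvature alone.

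\begin{theorem}\label{thm:main}
Let $f:\Sigma\to\R^n$ be an immersion of a compact connected $m$-manifold, possibly with boundary, where $n\geq m\geq2$. Then
\begin{equation}\label{eq:main}
\frac1{\omega_m}\int_\Sigma|\mathbf H_f|^{m-1}\,d\mu_f
+\frac1{\omega_{m-1}}\int_{\partial\Sigma}|\mathbf H_\partial|^{m-2}\,d\mu_\partial
\geq\V(f(\Sigma))>\diam(f(\Sigma)).
\end{equation}
The first inequality is an equality if and only if $f$ is an embedding onto one of the following:
\begin{itemize}
\item a closed convex surface in an affine $3$-space if $m=2$, or a round $m$-sphere if $m\geq3$;
\item a convex body in an affine $m$-space if $m\in\{2,3\}$, or a round $m$-ball if $m\geq4$.
\end{itemize}
In particular, for $m=2$ and every $n$,
\begin{equation}\label{eq:surface}
\diam(f(\Sigma))<\frac1\pi\int_\Sigma|\mathbf H_f|\,d\mu_f+\frac12\Length(\partial\Sigma).
\end{equation}
\end{theorem}

For $(m,n)=(2,3)$, estimate \eqref{eq:main} is \cite[Theorem~1.1]{Miura2026}. Neither coefficient in \eqref{eq:surface} can be lowered, since this is already impossible in $\R^3$.

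For $m\geq3$, the extremals for mean width are round, so the best diameter constant is a separate question. A natural candidate is the value of $\int|\mathbf H|^{m-1}$ per unit length on the cylinder $\Sph^{m-1}\times\R$, namely
\[
C_m\coloneqq\Bigl(\frac{m-1}m\Bigr)^{m-1}|\Sph^{m-1}|,
\qquad C_2=\pi,\quad C_3=\frac{16\pi}9,\quad C_4=\frac{27\pi^2}{32}.
\]
This candidate is correct exactly up to dimension four.

\begin{theorem}\label{thm:diameter}
Let $f:\Sigma\to\R^n$ be an immersion of a closed connected $m$-manifold.
\begin{enumerate}
\item[(i)] If $2\leq m\leq4$ and $n>m$ is arbitrary, then
\[
\int_\Sigma|\mathbf H_f|^{m-1}\,d\mu_f>C_m\diam(f(\Sigma)).
\]
\item[(ii)] If $m\geq5$ and $n=m+1$, then
\[
\int_\Sigma|\mathbf H_f|^{m-1}\,d\mu_f>\Lambda_mC_m\diam(f(\Sigma)),
\]
where $\Lambda_m\in(0,1)$ is defined in \eqref{eq:Lambda} through an ordinary differential equation.
\end{enumerate}
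Both constants are optimal. They are approached in \textup{(i)} by long capped cylinders, and in \textup{(ii)} by smoothings of a convex hypersurface of revolution with two conical tips.
\end{theorem}

For $m\geq5$ in higher codimension, the two theorems place the best constant between $\omega_m$ and $\Lambda_mC_m$, and we do not determine it. We also make no claim about intrinsic diameter.

Before this year, \eqref{eq:conjecture} was known for convex surfaces through Minkowski's formula \cite{Minkowski1903}, for constant mean curvature \cite{Topping1997}, and for simply connected surfaces of revolution \cite{Helmers2015,Miura2021}. Li--Wan--Zhang carried the axisymmetric arguments to higher dimensions. We know their work only from the account in \cite[Section~1.1]{Topping2026}, and we claim no priority for hypersurfaces of revolution.

With nonoptimal constants, Topping \cite{Topping2008} bounded even the intrinsic diameter by $\int|\mathbf H_f|^{m-1}$ for all $m$ and $n$. Versions with boundary are due to Menne--Scharrer \cite{MenneScharrer2026} and Miura \cite{Miura2022}. In $\R^3$, the sharp mean-width estimate has since been applied to the Minkowski inequality \cite{FogagnoloMazzieri2026,LuoWei2026}.

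Miura \cite[(1.2)]{Miura2022} conjectured the following statement in every ambient dimension. The case $n=3$ is \cite[Corollary~1.2]{Miura2026}, and Theorem~\ref{thm:main} settles the rest.

\begin{corollary}\label{cor:minimal}
Every minimal immersion $f:\Sigma\to\R^n$ of a compact connected surface with boundary satisfies
\[
\Length(\partial\Sigma)>2\diam(f(\Sigma))=2\diam(f(\partial\Sigma)).
\]
\end{corollary}

\begin{proof}
Set $\mathbf H_f=0$ in \eqref{eq:surface}, and use the convex hull property for the equality.
\end{proof}

The proofs in \cite{Topping2026,Miura2026} rely on the mean-convex hull of a solid in $\R^3$. We use neither a solid nor a hull. For $\xi\in\R^n$, we count the components of the superlevel sets of $\langle\xi,f\rangle$ in $\Sigma$ and integrate over the levels. The result is a one-homogeneous function $\Phi(\xi)$ lying above the support function of $f(\Sigma)$. For domains in $\R^3$, this \emph{component function} was introduced by Li--Li \cite{LiLi2026}, who proved a distributional upper bound for $(\Delta_{\Sph^2}+2)\Phi$ for generic polynomial surfaces \cite[Theorem~7.9]{LiLi2026}. Their work is the closest to ours in method. See also \cite{LiLiSpheres2026} for embedded spheres in $\R^{m+1}$ under a curvature condition.

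Our key estimate bounds the \emph{full Hessian} of $\Phi$, for immersions with boundary in any dimension and codimension. It rests on the Mayer--Vietoris sequence, which forces the corners of $\Phi$ to be concave without any classification of singularities. The trace of this estimate gives Theorem~\ref{thm:main} after an integration over the normal bundle in the manner of Chern--Lashof \cite{ChernLashof1957}. For Theorem~\ref{thm:diameter}, we test the Hessian against matrix fields that single out the direction of a diameter.

Section~\ref{sec:hessian} contains the Hessian estimate. Theorems~\ref{thm:main} and~\ref{thm:diameter} are proved in Sections~\ref{sec:width} and~\ref{sec:diameter}, respectively.

\section{A Hessian estimate for the component function}\label{sec:hessian}

Enlarging the ambient space if necessary, we assume $n>m$ from now on.

The \emph{strata} of $\Sigma$ are its interior and its boundary. A \emph{critical point} of a smooth function $h$ on $\Sigma$ means a critical point of its restriction to a stratum. We call $h$ \emph{Morse} if these points are nondegenerate in their strata and $dh\neq0$ along $\partial\Sigma$. We call it \emph{excellent} if, in addition, they have distinct values.

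Let $b(h,c)$ be the number of connected components of $\{h>c\}\subset\Sigma$, and set
\[
P(h)\coloneqq\int_{\min h}^{\max h}\bigl(b(h,c)-1\bigr)\,dc\geq0,
\qquad \Phi(h)\coloneqq\max h+P(h).
\]
Thus $\Phi(h)=c_*+\int_{c_*}^\infty b(h,c)\,dc$ for every $c_*<\min h$. In topological data analysis, $P$ is known as the total persistence in degree zero.

We use two standard facts of Morse theory on manifolds with boundary; see, for instance, \cite{Laudenbach2011}. Here $\eta$ is the outward conormal.
\begin{enumerate}
\item[(M1)] If $c$ is not a critical value of any member of a smooth family $(h_\sigma)_{0\leq\sigma\leq1}$, then $b(h_\sigma,c)$ is independent of $\sigma$.
\item[(M2)] Let $p$ be a critical point of an excellent function $h$, and lower $c$ through $h(p)$. If $p\in\partial\Sigma$ and $dh(\eta)<0$, the homotopy type of $\{h>c\}$ does not change. Otherwise one cell is attached, of dimension equal to the number of positive eigenvalues of the Hessian along the stratum.
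\end{enumerate}
For excellent $h$, let $\epsilon(p)\in\{0,\pm1\}$ be the change of $b(h,c)$ in (M2). It equals $1$ exactly at local maxima. Since $\Sigma$ is connected,
\begin{equation}\label{eq:sum}
\sum_p\epsilon(p)=1,\qquad \Phi(h)=\sum_p\epsilon(p)h(p).
\end{equation}

For an immersion $f$ and $\xi\in\R^n$, write
\[
h_\xi\coloneqq\langle\xi,f\rangle,\qquad u_f(\xi)\coloneqq\max h_\xi,\qquad P_f(\xi)\coloneqq P(h_\xi).
\]
For $p\in\Sigma$, let $T_p\subset\R^n$ be the tangent space of the immersed stratum through $p$. Let $d\in\{m,m-1\}$ be its dimension, let $\mathbf H$ be the mean curvature vector of that stratum, and put $N_p\coloneqq T_p^\perp$. We equip $N_f\coloneqq\{(p,\xi):\xi\in N_p\}$ with the measure $d\lambda$ given by $d\mu_f\,d\xi$ over the interior and by $d\mu_\partial\,d\xi$ over the boundary.

The point $p$ is critical for $h_\xi$ exactly when $(p,\xi)\in N_f$. In this case, let $A^\xi:T_p\to T_p$ be minus the Hessian of $h_\xi$ along the stratum, so that
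\[
\tr A^\xi=-d\,\langle\mathbf H,\xi\rangle.
\]
The cofactor operator $\cof A^\xi$, which is the identity when $d=1$, is extended by zero on $N_p$. The map $N_f\ni(p,\xi)\mapsto\xi\in\R^n$ has Jacobian $|\det A^\xi|$. Finally, set
\[
S_f\coloneqq\{(p,\xi)\in N_f: h_\xi\text{ is excellent and }\epsilon(p)\neq0\}.
\]
By (M2), at each point of $S_f$,
\begin{equation}\label{eq:selected}
\begin{gathered}
A^\xi\text{ has at most one negative eigenvalue},\qquad \epsilon(p)=\operatorname{sign}\det A^\xi,\\
\langle\xi,\eta\rangle>0\quad\text{if }p\in\partial\Sigma.
\end{gathered}
\end{equation}

An \emph{admissible pair} $(Q,w)$ consists of a Borel field $Q$ of positive semidefinite symmetric matrices on $\R^n$ with $|Q(\xi)|\leq Ce^{-|\xi|}$, and a function $w\geq0$ with $|\xi|w\in L^1(\R^n)$, such that
\begin{equation}\label{eq:admissible}
\int_{\R^n}\tr(QD^2u)\,d\xi=\int_{\R^n}wu\,d\xi
\end{equation}
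for all positively one-homogeneous $u\in C^\infty(\R^n\setminus\{0\})$.

We will apply the Hessian estimate in the following integrated form.

\begin{theorem}\label{thm:hessian}
There is a $C^2$-dense set of immersions $f:\Sigma\to\R^n$ such that every admissible pair satisfies
\begin{equation}\label{eq:hessian}
\int_{\R^n}w\,(u_f+P_f)\,d\xi\leq\int_{S_f}\tr\bigl(Q(\xi)\cof A^\xi\bigr)\,d\lambda.
\end{equation}
\end{theorem}

We work with an algebraic model of $\Sigma$. The Nash--Tognoli theorem \cite[Chapter~14]{BCR1998} states that every closed manifold is diffeomorphic to a compact nonsingular real algebraic set $M\subset\R^l$. Apply it to $\Sigma$, or to its double if $\partial\Sigma\neq\varnothing$, and approximate a defining function of $\Sigma$ by a polynomial. We may then assume that $\Sigma=M\cap\{\rho\geq0\}$, where $\rho$ is a polynomial and $0$ is a regular value of $\rho|_M$.

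The next lemma determines the sign of the corners of $\Phi$.

\begin{lemma}\label{lem:corner}
Let $h$ be a polynomial with finitely many critical points on $\Sigma$, let $Z\in C^\infty(\Sigma)$ be nonzero at each of them, and let $c\in\R$. Then, for all small $t>0$,
\[
b(h+tZ,c)+b(h-tZ,c)\leq b(h+t,c)+b(h-t,c).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Only the signs of $Z$ matter.}
Suppose that $Z_0,Z_1\in C^\infty(\Sigma)$ have the same nonzero sign at each critical point of $h$. We claim that $b(h+tZ_0,c)=b(h+tZ_1,c)$ for small $t>0$.

Put $Z_\sigma\coloneqq(1-\sigma)Z_0+\sigma Z_1$. If the claim fails, (M1) gives $t_j\downarrow0$, $\sigma_j\in[0,1]$, and critical points $p_j$ of $h+t_jZ_{\sigma_j}$ at level $c$. Along a subsequence, the $p_j$ lie in one stratum and converge to a critical point $p$ of $h$ with $h(p)=c$. With gradients taken in that stratum, we have for large $j$
\[
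|\nabla h(p_j)|\leq Ct_j,\qquad |h(p_j)-c|=t_j|Z_{\sigma_j}(p_j)|\geq t_j/C.
\]
On the analytic manifold $M$ or $\partial\Sigma$, the \L ojasiewicz inequality \cite{Lojasiewicz1965} gives $|h-c|^\kappa\leq C|\nabla h|$ near $p$ for some $\kappa\in(0,1)$. Hence $t_j^\kappa\leq Ct_j$, a contradiction.

\emph{Step 2: Mayer--Vietoris.}
Choose smooth $\chi_\pm:\Sigma\to[0,1]$ with disjoint supports such that $\chi_\pm=1$ at the critical points where $\pm Z>0$. Set $U_\pm\coloneqq\{h+t(2\chi_\pm-1)>c\}$. Then
\[
U_+\cap U_-=\{h-t>c\},\qquad U_+\cup U_-=\{h+t(2\chi_++2\chi_--1)>c\}.
\]
By Step~1, for small $t$ the set $U_\pm$ has $b(h\pm tZ,c)$ components, and $U_+\cup U_-$ has $b(h+t,c)$ components. The assertion follows by counting ranks in the exact sequence
\[
H_0(U_+\cap U_-)\to H_0(U_+)\oplus H_0(U_-)\to H_0(U_+\cup U_-)\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hessian}]
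We bound the second derivative of $\Phi(\xi)\coloneqq\Phi(h_\xi)$ along almost every line and then integrate. For the basic properties of semialgebraic sets and their dimensions, see \cite[Chapters~2 and~9]{BCR1998}.

\emph{Step 1: Generic polynomial immersions.}
Let $\mathcal P$ be the space of polynomial maps $\R^l\to\R^n$ of degree at most $D$, where $D\geq3$. Let $E$ be the semialgebraic set of all $(f,\xi,p,q)$ such that $f\in\mathcal P$, $\xi\neq0$, and $p\neq q$ are critical points of $\langle\xi,f\rangle$ with the same value.

Cubic polynomials realize arbitrary one-jets at two distinct points. Hence, for fixed $\xi$ and fixed $p,q$ in strata of dimensions $d,d'$, these are $d+d'+1$ independent linear conditions on $f$. Thus $\dim E\leq\dim\mathcal P+n-1$, and the fiber $E_f$ has dimension at most $n-1$ for almost every $f\in\mathcal P$. As $D$ is arbitrary, the polynomial immersions with this property are $C^2$-dense among immersions. Fix one of them.

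Projecting $E_f$ to $\R^n$ shows that $h_\xi$ has distinct critical values for almost every $\xi$. Also, $h_\xi$ is Morse for almost every $\xi$. This follows from Sard's theorem on $N_f$, and from the fact that the normal bundle of $f$ restricted to $\partial\Sigma$ has dimension $n-1$. So the $\xi$ for which $h_\xi$ is not excellent form a semialgebraic null set.

If $\xi\neq0$ and $h_\xi$ has infinitely many critical points, then it has an arc of them, on which it is constant. The fiber of $E_f$ over $\xi$ then has dimension at least two. Such $\xi$ therefore form a set of dimension at most $n-3$.

Consequently, for each $e\in\Sph^{n-1}$, almost every line $\xi(t)=\xi_0+te$ has two properties: every $h_{\xi(t)}$ has finitely many critical points, and $h_{\xi(t)}$ is excellent apart from finitely many exceptional times.

\emph{Step 2: Between exceptional times.}
For almost every $\xi$, define
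\[
R(\xi)\coloneqq\sum_{p:\,(p,\xi)\in S_f}\frac{\cof A^\xi}{|\det A^\xi|}.
\]
The area formula and \eqref{eq:sum} show that $R$ and $\Phi$ are locally integrable. Fix a line as in Step~1 on which $R$ is locally integrable, and put $Y\coloneqq h_e$ and $\phi(t)\coloneqq\Phi(\xi(t))$.

On each of the finitely many open intervals of nonexceptional times, the critical points form finitely many smooth curves $p_i(t)$. The signs $\epsilon(p_i(t))$ are constant by (M1). Differentiating the critical point equation gives $A^{\xi(t)}df(p_i')=e^\top$, where $e^\top$ is the projection of $e$ to $T_{p_i}$. The critical values $c_i(t)$ thus satisfy
\[
c_i'=Y(p_i),\qquad c_i''=\langle(A^{\xi(t)})^{-1}e^\top,e^\top\rangle.
\]
By \eqref{eq:sum} and \eqref{eq:selected},
\begin{equation}\label{eq:smooth}
\phi''(t)=\langle R(\xi(t))e,e\rangle.
\end{equation}
The curves $p_i$ are bounded and semialgebraic, so they have one-sided limits at exceptional times. These limits are critical points. In particular, $\phi'$ has finite one-sided limits.

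\emph{Step 3: At an exceptional time.}
Let the time be $t=0$, and write $h\coloneqq h_{\xi_0}$. Each component of a superlevel set contains a critical point, so $b(h+tY,c)$ is bounded uniformly in $t$ and $c$. We have
\[
\phi(t)-\phi(0)=\int_\R\bigl(b(h+tY,c)-b(h,c)\bigr)\,dc.
\]
Fix $L>\max|Y|$. For small $|t|$, the bound $|c_i'|<L$ and (M1) show that the integrand vanishes unless $c$ is within $L|t|$ of a critical value $c_0$ of $h$. In particular, $\phi$ is continuous at $0$. Substituting $c=c_0\pm t\tau$, we obtain for small $t>0$
\begin{multline*}
\frac{\phi(t)+\phi(-t)-2\phi(0)}t
=\sum_{c_0}\int_{-L}^L\Bigl[b(h+t(Y-\tau),c_0)+b(h-t(Y-\tau),c_0)\\
-b(h-t\tau,c_0)-b(h+t\tau,c_0)\Bigr]\,d\tau.
\end{multline*}
For $\tau\neq0$ and small $t$, the two subtracted terms add up to $b(h+t,c_0)+b(h-t,c_0)$ by (M1). For all but finitely many $\tau$, Lemma~\ref{lem:corner} applies with $Z=Y-\tau$, so the integrand is nonpositive for small $t$. It is also bounded, and Fatou's lemma gives $\phi'(0+)\leq\phi'(0-)$.

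Combining this with \eqref{eq:smooth} and Fubini's theorem, we conclude that
\begin{equation}\label{eq:distribution}
\partial_e^2\Phi\leq\langle Re,e\rangle\quad\text{in the sense of distributions, for every }e\in\Sph^{n-1}.
\end{equation}

\emph{Step 4: Integration.}
Let $\rho_\delta\geq0$ be a smooth approximate identity on $SO(n)$, and set
\[
\Phi_\delta(\xi)\coloneqq\int\Phi(O\xi)\rho_\delta(O)\,dO,\qquad
R_\delta(\xi)\coloneqq\int O^{-1}R(O\xi)O\,\rho_\delta(O)\,dO.
\]
These are smooth away from the origin and homogeneous of degrees $1$ and $-1$. They converge to $\Phi$ and $R$ in $L^1(\Sph^{n-1})$. By \eqref{eq:distribution}, $D^2\Phi_\delta\leq R_\delta$ pointwise, so \eqref{eq:admissible} and $Q\geq0$ give
\[
\int w\Phi_\delta\,d\xi\leq\int\tr(QR_\delta)\,d\xi.
\]
Since $\Phi_\delta\geq-|\xi|\max|f|$, Fatou's lemma along a subsequence yields $\int w\Phi\leq\int\tr(QR)$. By the area formula, this is \eqref{eq:hessian}.
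\end{proof}

\section{The mean-width estimate}\label{sec:width}

To bound the right-hand side of \eqref{eq:hessian}, we use a weighted form of Maclaurin's inequality. Only the case $x=1$ is needed in this section.

\begin{lemma}\label{lem:algebra}
Let $k\geq1$ and $x\in[0,1]$, let $v\in\R^{k+1}$ be a unit vector, and put
\[
Q_x\coloneqq I+(k-1)(1-x)\,v\otimes v.
\]
If a symmetric matrix $A$ of size $k+1$ has at most one negative eigenvalue, then
\begin{equation}\label{eq:algebra}
\tr(Q_x\cof A)\leq\frac{(\tr A)_+^k}{(k+x)^{k-1}}.
\end{equation}
If $x=1$, $k\geq2$, and $\tr A>0$, then equality forces $A$ to be a multiple of $I$.
\end{lemma}

\begin{proof}
Let $F(A)\coloneqq\tr(Q_x\cof A)$, so that $F(A+tQ_x)=\frac d{dt}\det(A+tQ_x)$. The determinant has only real roots in $t$, and the roots of its derivative interlace them. Thus $F$ is a hyperbolic polynomial of degree $k$. By G\aa rding's theorem \cite{Garding1959}, the cone
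\[
\Gamma\coloneqq\{A:F(A+tQ_x)>0\text{ for all }t\geq0\}
\]
is open and convex, and $F^{1/k}$ is concave on it.

We may assume $F(A)>0$. By hypothesis, $\det(A+tQ_x)$ has at most one positive root, counted with multiplicity. By interlacing, so does $F(A+tQ_x)$. The latter is positive at $t=0$ and for large $t$, so it has no positive root. Hence $A\in\Gamma$.

The matrix $A_0\coloneqq I-(1-x)v\otimes v$ is positive semidefinite, and direct computation gives $F(A_0)=k+x$ and $DF(A_0)[A]=k\tr A$. In particular, $A_0\in\Gamma$. Concavity and homogeneity now give
\[
F(A)^{1/k}\leq D(F^{1/k})(A_0)[A]=(k+x)^{\frac1k-1}\tr A,
\]
which is \eqref{eq:algebra}. For $x=1$, $F$ is the $k$th elementary symmetric function of the eigenvalues, and the last assertion is the equality case of Maclaurin's inequality on $\Gamma$.
\end{proof}

Let $\gamma(\xi)\coloneqq(2\pi)^{-n/2}e^{-|\xi|^2/2}$. Sudakov's Gaussian formula for the mean width reads
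\begin{equation}\label{eq:sudakov}
\V(f(\Sigma))=\sqrt{2\pi}\int_{\R^n}u_f\gamma\,d\xi.
\end{equation}
Indeed, the two sides are proportional by polar coordinates, and they agree on segments. Moreover, if $\dim T_p=d\geq2$ and $\nu\in N_p$ is a unit vector, then
\begin{equation}\label{eq:moment}
\sqrt{2\pi}\int_{N_p}\langle\xi,\nu\rangle_+^{d-1}\gamma\,d\xi
=\frac{\Gamma(d/2)}{2\pi^{d/2}}=\frac1{|\Sph^{d-1}|}=\frac1{d\omega_d}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: The inequalities.}
The pair $(\gamma I,\gamma)$ is admissible, because one-homogeneous functions satisfy $\int\gamma\Delta u=\int\gamma\langle\xi,\nabla u\rangle=\int\gamma u$. Define $G_f\geq0$ on $N_f$ by
\[
G_f(p,\xi)\coloneqq
\begin{cases}
d\,\langle-\mathbf H,\xi\rangle_+^{d-1}&\text{if }d\geq2,\\
\mathbf 1_{\{\langle\xi,\eta\rangle>0\}}&\text{if }d=1.
\end{cases}
\]
By \eqref{eq:selected} and Lemma~\ref{lem:algebra}, we have $\tr\cof A^\xi\leq G_f$ on $S_f$. Let $\mathcal E(f)$ be the left-hand side of \eqref{eq:main}. Then $\sqrt{2\pi}\int_{N_f}G_f\gamma\,d\lambda=\mathcal E(f)$. This follows from \eqref{eq:moment} for $d\geq2$, while for $d=1$ each half-space contributes $1/2=1/\omega_1$.

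Choose immersions $f_j\to f$ in $C^2$ as in Theorem~\ref{thm:hessian}. From \eqref{eq:hessian} and \eqref{eq:sudakov},
\begin{equation}\label{eq:deficit}
\int_{\R^n}P_{f_j}\gamma\,d\xi
+\int_{N_{f_j}}\bigl(G_{f_j}-\mathbf 1_{S_{f_j}}\tr\cof A^\xi\bigr)\gamma\,d\lambda
\leq\frac{\mathcal E(f_j)-\V(f_j(\Sigma))}{\sqrt{2\pi}}.
\end{equation}
Both integrands are nonnegative, so the first inequality in \eqref{eq:main} follows as $j\to\infty$.

Next, $u_f$ dominates the support function of a segment realizing the diameter. It does so strictly on an open set, because $f(\Sigma)$ is not contained in that segment. This proves the second inequality.

\emph{Step 2: Consequences of equality.}
Assume $\mathcal E(f)=\V(f(\Sigma))$. Then both integrals in \eqref{eq:deficit} tend to zero. We claim:
\begin{enumerate}
\item[(a)] each Morse function $h_\xi$ has exactly one local maximum point $p_\xi$;
\item[(b)] if $h_\xi$ is Morse and $G_f(p,\xi)>0$, then $p=p_\xi$;
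\item[(c)] if $G_f(p,\xi)>0$, then $A^\xi\geq0$, and $A^\xi$ is a multiple of $I$ when $d\geq3$.
\end{enumerate}

Suppose that a Morse function $h_\xi$ has local maxima $p_1\neq p_2$ with $c\coloneqq h_\xi(p_1)\leq h_\xi(p_2)$. Choose $\delta>0$ and a closed neighborhood of $p_1$, not containing $p_2$, on whose frontier $h_\xi\leq c-3\delta$. Any function uniformly within $\delta$ of $h_\xi$ has disconnected superlevel sets at the levels in $(c-2\delta,c-\delta)$. Thus $P_{f_j}\geq\delta$ on a fixed neighborhood of $\xi$ for large $j$. This contradiction proves (a).

Now let $h_\xi$ be Morse. For large $j$ and $\xi'$ near $\xi$, the function $\langle\xi',f_j\rangle$ has a single local maximum, which is close to $p_\xi$. When this function is excellent, \eqref{eq:sum} shows that $\epsilon$ vanishes at all its other critical points. If $p\neq p_\xi$, a fixed neighborhood of $(p,\xi)$ therefore misses $S_{f_j}$. If also $G_f(p,\xi)>0$, the second integral in \eqref{eq:deficit} stays away from zero. This proves (b).

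If (c) failed with $d\geq3$, then either $A^\xi$ would have two negative eigenvalues, or $\tr\cof A^\xi<G_f$ by Lemma~\ref{lem:algebra}. Both conditions are open, so the second integral would again stay away from zero. If (c) failed with $d\leq2$, then $\det A^\xi<0$. The map $(p,\xi)\mapsto\xi$ would be a local diffeomorphism there, so after a small displacement we could assume that $h_\xi$ is Morse. This contradicts (b).

\emph{Step 3: Equality for closed $\Sigma$.}
The open set $\{\mathbf H_f\neq0\}$ is nonempty. If $m\geq3$, it is totally umbilic by (c). The Codazzi equation makes $|\mathbf H_f|$ locally constant on it, so it is all of $\Sigma$. Hence $f$ is a covering of a round sphere, and thus an embedding.

Let $m=2$, and let $K$ be the Gauss curvature. Where $\mathbf H_f\neq0$, every $A^\xi$ is semidefinite by (c) and continuity, so $K\geq0$ there. Thus $f$ is minimal on $U\coloneqq\{K<0\}$. In a local conformal coordinate $z$, the function $f_z\wedge f_{zz}$ is holomorphic and nonzero on $U$. It vanishes on the frontier of $U$, where $\mathbf H_f=0$ and $K=0$ force the second fundamental form to vanish.

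Rad\'o's theorem states that a continuous function which is holomorphic off its zero set is holomorphic \cite[Chapter~12]{Rudin1987}. So the extension of $(f_z\wedge f_{zz})|_U$ by zero is holomorphic in each chart. Its zero set $\Sigma\setminus U$ has interior points, and the identity theorem gives $U=\varnothing$.

It follows that the second fundamental form vanishes wherever $\mathbf H_f=0$, and hence that all $A^\xi$ are semidefinite. By (a), applied to $\pm\xi$, each Morse height function has exactly two critical points. By the theorem of Chern--Lashof \cite{ChernLashof1957}, such an immersion is an embedding onto a convex surface in an affine $3$-space.

\emph{Step 4: Equality with boundary.}
Let $h_\xi$ be Morse, and let $p$ be a local maximum of $h_\xi|_{\partial\Sigma}$. Then $A^\xi>0$, and we claim that $G_f(p,\xi)>0$. For $m\geq3$, this holds because $\tr A^\xi>0$. For $m=2$, the alternative $\langle\xi,\eta\rangle<0$ contradicts (c) at $(p,-\xi)$. By (b), we get $p=p_\xi$.

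Thus $h_\xi|_{\partial\Sigma}$ has only one local maximum, and it is the global maximum of $h_\xi$. In particular, $\partial\Sigma$ is connected and $\V(f(\partial\Sigma))=\V(f(\Sigma))$.

If $m=2$, the boundary curve therefore has total curvature $2\pi$. By Fenchel's theorem it is an embedded convex plane curve, and Cauchy's formula gives $\V(f(\partial\Sigma))=\frac12\Length(\partial\Sigma)$. Hence $\mathbf H_f=0$. If $m\geq3$, we apply \eqref{eq:main} to the closed manifold $\partial\Sigma$. We find that $\mathbf H_f=0$ and that $f|_{\partial\Sigma}$ is one of the equality cases of Step~3.

In either case, $f$ embeds $\partial\Sigma$ onto the boundary of a convex body $\Omega$ in an affine $m$-space, and $\Omega$ is a ball if $m\geq4$. The maximum principle gives $f(\Sigma)\subset\Omega$. Then $f:\Sigma\to\Omega$ is a local diffeomorphism preserving interiors and boundaries. It is therefore a covering, and hence a diffeomorphism.

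Conversely, equality holds for convex surfaces by Minkowski's formula, and for round spheres because $\V(\Sph^m)=|\Sph^m|/\omega_m$. For the listed bodies, apply these two facts or Cauchy's formula to the boundary.
\end{proof}

\section{The optimal diameter constants}\label{sec:diameter}

In this section, $\Sigma$ is closed, $k\coloneqq m-1$, and $\ell\coloneqq\diam(f(\Sigma))$. After a translation, $f(\Sigma)$ contains $0$ and $\ell e$ for some unit vector $e$, so that
\begin{equation}\label{eq:segment}
u_f(\xi)\geq\ell\langle\xi,e\rangle_+.
\end{equation}
We now choose admissible pairs adapted to $e$.

\begin{proof}[Proof of Theorem~\ref{thm:diameter}(i)]
The case $m=2$ is \eqref{eq:surface}. Put $\alpha\coloneqq0$ if $k=2$, and $\alpha\coloneqq1/6$ if $k=3$.

\emph{Step 1: The admissible pair.}
Write $\xi=te+\xi'$ with $\xi'\perp e$, and let $\bar\gamma$ be the standard Gaussian density on $e^\perp$. Set
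\[
g(t)\coloneqq(1+\alpha t^2)e^{-t^2/2},\qquad
Q(\xi)\coloneqq g(t)\bar\gamma(\xi')\bigl(I+(k-1)e\otimes e\bigr).
\]
For one-homogeneous $u$, Euler's identity gives $\langle\xi',\nabla u\rangle=u-tu_t$. Integrating by parts, we obtain
\[
\int\tr(QD^2u)\,d\xi=\int g\bar\gamma\,(ku_{tt}+u-tu_t)\,d\xi=\int wu\,d\xi,
\]
where
\[
w\coloneqq(kg''+tg'+2g)\bar\gamma=
\begin{cases}
t^2e^{-t^2/2}\bar\gamma&\text{if }k=2,\\
\bigl(\frac{t^2}6+\frac{t^4}3\bigr)e^{-t^2/2}\bar\gamma&\text{if }k=3.
\end{cases}
\]
Thus $(Q,w)$ is admissible, $w>0$ almost everywhere, and $\int wt_+\,d\xi=k$. Since \eqref{eq:segment} is strict on an open set, $\int wu_f\,d\xi>k\ell$.

\emph{Step 2: The curvature bound.}
Fix $p\in\Sigma$, and let $x\in[0,1]$ be the squared length of the normal component of $e$. The compression of $I+(k-1)e\otimes e$ to $T_p$ has the form $Q_x$ of Lemma~\ref{lem:algebra}. Write $\mathbf H_f=-|\mathbf H_f|\nu$ with a unit normal $\nu$. By \eqref{eq:selected}, \eqref{eq:algebra}, and \eqref{eq:moment}, the integral of $\tr(Q\cof A^\xi)$ over the fiber of $S_f$ at $p$ is at most
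\[
\frac{(m|\mathbf H_f|)^k}{(k+x)^{k-1}}\sqrt{2\pi}\int_{N_p}(1+\alpha t^2)\langle\xi,\nu\rangle_+^k\gamma\,d\xi
=\frac{(m|\mathbf H_f|)^k}{|\Sph^k|}\cdot\frac{1+\alpha(x+k\langle e,\nu\rangle^2)}{(k+x)^{k-1}}.
\]
Here we used that the Gaussian moment of order $k+2$ on a half-line is $k+1$ times that of order $k$.

Now $\langle e,\nu\rangle^2\leq x$, and $1+\alpha(k+1)x\leq(1+x/k)^{k-1}$ for both values of $k$. So the last expression is at most $k|\mathbf H_f|^k/C_m$. Theorem~\ref{thm:hessian} gives
\[
\int wu_f\,d\xi\leq\frac k{C_m}\int_\Sigma|\mathbf H_f|^k\,d\mu_f
\]
for a dense set of immersions, and hence for all immersions by continuity. Together with Step~1, this proves the inequality.

A unit cylinder of length $L$ with two fixed caps has energy $C_mL+O(1)$ and diameter $L+O(1)$. Thus the constant is optimal.
\end{proof}

For the rest of the section, let $k\geq4$ and $n=m+1$. Let $\varphi\in[-\pi/2,\pi/2]$ be the latitude on $\Sph^m$ with poles $\pm e$, and abbreviate $s\coloneqq\sin\varphi$ and $c\coloneqq\cos\varphi$. Set
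\[
\theta\coloneqq\frac{k-3}{(k-1)^2}\in\Bigl(0,\frac1k\Bigr),\qquad
B(y)\coloneqq(1+y)^{k-1},\qquad a(y)\coloneqq(1-(k-1)y)B(y).
\]
Since $da/dy=-k(k-1)y(1+y)^{k-2}$, the function $a$ decreases strictly from $a(0)=1$. It remains positive on $[0,1/k]$.

Given a function $y(\varphi)$, we regard $a$ and $B$ as functions of $\varphi$, and primes denote $\varphi$-derivatives. Define
\begin{align*}
\Psi&\coloneqq y+(1-ky)\tan^2\varphi-\theta,\\
w_0&\coloneqq a''+(B'-2ka')\tan\varphi+(k-1)^2B\Psi.
\end{align*}
Direct differentiation shows that every smooth $u(\varphi)$ satisfies
\begin{equation}\label{eq:green}
\begin{gathered}
\bigl[a(u''+u)+B(u-u'\tan\varphi)\bigr]c^k=w_0uc^k+J[u]',\\
J[u]\coloneqq ac^ku'-(ac^k)'u-Bc^{k-1}su.
\end{gathered}
\end{equation}
Taking $u=s$, we find
\begin{equation}\label{eq:J}
J[s]=c^{k-1}\bigl[a(1+(k-1)s^2)-Bs^2-a'cs\bigr],\qquad J[s]'=-w_0sc^k.
\end{equation}
One particular solution of $w_0=0$ provides both the admissible pair and the extremal shape.

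\begin{lemma}\label{lem:ode}
There are $\varphi_0\in(0,\pi/2)$ with $\tan^2\varphi_0>\theta$ and an even continuous function $y:[-\pi/2,\pi/2]\to[0,\theta)$ with the following properties.
\begin{enumerate}
\item[(i)] On $(-\varphi_0,\varphi_0)$, $y$ is smooth, $w_0=0$, and $0<y\leq C(\varphi_0-|\varphi|)$.
\item[(ii)] We have $y=0$ for $|\varphi|\geq\varphi_0$, and $a(y(\varphi))$ is of class $C^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shoot from the equator.

\emph{Step 1: Three types of solutions.}
Where $y>0$, the equation $w_0=0$ takes the form
\begin{equation}\label{eq:ode}
y''=\frac{(k-1)(1+y)}{ky}\,\Psi+y'\,\Theta(\varphi,y,y'),
\end{equation}
with $\Theta$ smooth. Let $y$ be the solution with $y(0)=y_0\in(0,\theta)$ and $y'(0)=0$. It is even, and $y''(0)<0$. By \eqref{eq:J}, $J[s]$ is constant and equal to $a(y_0)$. In other words,
\begin{equation}\label{eq:first}
-a'cs=F(\varphi,y)\coloneqq a(y_0)c^{1-k}-a(y)(1+(k-1)s^2)+B(y)s^2.
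\end{equation}
For $\varphi>0$, the left-hand side has the sign of $y'$.

Let $(0,\varphi_0)$ be the maximal interval on which $y>0$ and $y'<0$. We have $\varphi_0<\pi/2$, since $F\to+\infty$ as $\varphi\to\pi/2$, uniformly for $y\in[0,\theta]$. Exactly one of the following occurs:
\begin{enumerate}
\item[(A)] $y(\varphi_0)=0$ and $F(\varphi_0,0)<0$;
\item[(B)] $y(\varphi_0)>0$ and $y'(\varphi_0)=0$;
\item[(C)] $y(\varphi_0)=0$ and $F(\varphi_0,0)=0$.
\end{enumerate}

In case (C), the function $q\coloneqq c^{k-1}(1+(k-2)s^2)$ satisfies $q(\varphi_0)=a(y_0)<1=q(0)$. Since $q'=(k-1)^2(\theta-\tan^2\varphi)sc^k$, this implies $\tan^2\varphi_0>\theta$.

In case (B), we have $y''(\varphi_0)\geq0$. If $y''(\varphi_0)=0$, then $\Psi(\varphi_0)=0<\Psi'(\varphi_0)$, and \eqref{eq:ode} gives $y'''(\varphi_0)>0$. This would make $y'$ positive just before $\varphi_0$. Hence $y''(\varphi_0)>0$ and $\Psi(\varphi_0)>0$. In particular, $\tan^2\varphi_0>\theta-y_0$.

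\emph{Step 2: Types \textup{(A)} and \textup{(B)} are open and nonempty.}
Type (B) is open in $y_0$ by continuous dependence, since $y'$ has simple zeros at $0$ and $\varphi_0$. For the initial value $y_0=\theta$, equation \eqref{eq:ode} gives $y=\theta+\beta\varphi^4+O(\varphi^6)$ with $\beta>0$. Thus, for $y_0$ slightly below $\theta$, the derivative $y'$ becomes positive before $y$ vanishes. These values are of type (B).

For a value of type (A), there are $\delta>0$ and a neighborhood of $(\varphi_0,0)$ on which $F\leq-\delta$ for all nearby initial values. Nearby solutions remain decreasing until they are as close to $(\varphi_0,0)$ as we wish. From then on, $a'\geq\delta$ by \eqref{eq:first}, so $a$ reaches $1$, and $y$ reaches $0$, within that neighborhood. Hence type (A) is open.

As $y_0\downarrow0$, the function $F$ converges, uniformly for $0\leq y\leq y_0$ and locally uniformly in $\varphi$, to
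\[
c^{1-k}-1-(k-2)s^2=-\tfrac{k-3}2s^2+O(s^4).
\]
Choose $\varphi_1>0$ with $\tan^2\varphi_1<\theta/2$ such that this limit is negative on $(0,\varphi_1]$. If a small $y_0$ were of type (B) or (C), Step~1 would give $\varphi_0>\varphi_1$. By \eqref{eq:first}, $a$ would then increase by at least a fixed positive amount on $[\varphi_1/2,\varphi_1]$. This is impossible, since $a(y_0)\leq a\leq1$ and $a(y_0)\to1$. Thus small values are of type (A).

\emph{Step 3: Conclusion.}
Since $(0,\theta)$ is connected, some $y_0$ is of type (C). Extend this solution by zero for $|\varphi|\geq\varphi_0$. By \eqref{eq:first}, $a'\to0$ at $\varphi_0$, which proves (ii).

Put $\delta\coloneqq\varphi_0-\varphi$. Since $F$ is smooth and $F(\varphi_0,0)=0$, equation \eqref{eq:first} gives $y|y'|\leq C(y+\delta)$ for small $\delta>0$. Integrating over $[\varphi,\varphi_0]$ and using that $y$ decreases, we obtain $y^2\leq C(y\delta+\delta^2)$. Hence $y\leq C\delta$, which completes (i).
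\end{proof}

With $y$ as in Lemma~\ref{lem:ode}, define
\begin{equation}\label{eq:Lambda}
\Lambda_m\coloneqq a(y(0))\in(a(\theta),1).
\end{equation}
The optimality proved below shows that this number does not depend on the choice of $y$.

\begin{proof}[Proof of Theorem~\ref{thm:diameter}(ii)]
\emph{Step 1: The admissible pair.}
At $\nu\in\Sph^m\setminus\{\pm e\}$, let $Q_0(\nu)$ annihilate $\nu$, have eigenvalue $a$ along the meridian, and have eigenvalue $B/k$ in the remaining $k$ directions. Put $Q_0(\pm e)\coloneqq0$. Define
\[
Q(r\nu)\coloneqq m\,Q_0(\nu),\qquad w(r\nu)\coloneqq m\,r^{-2}w_0(\nu)\qquad(0<r<1),
\]
and let both vanish elsewhere. By Lemma~\ref{lem:ode}, $w_0=0$ for $|\varphi|<\varphi_0$, and
\[
w_0=(k-1)^2(\tan^2\varphi-\theta)>0\qquad\text{for }\varphi_0<|\varphi|<\pi/2.
\]

Since $m\int_0^1r^k\,dr=1$, condition \eqref{eq:admissible} reduces to $\int_{\Sph^m}\tr(Q_0D^2u)=\int_{\Sph^m}w_0u$. Averaging over the rotations that fix $e$, we may assume that $u|_{\Sph^m}$ depends only on $\varphi$. Then $D^2u$ has eigenvalue $u''+u$ along the meridian and eigenvalue $u-u'\tan\varphi$ in the other $k$ tangent directions. The required identity follows by integrating \eqref{eq:green}, because $J[u]$ is continuous at $\pm\varphi_0$ and vanishes at the poles. Thus $(Q,w)$ is admissible.

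\emph{Step 2: The inequality.}
By \eqref{eq:J}, $\int_0^{\pi/2}w_0sc^k\,d\varphi=\Lambda_m$. At a point of $f^{-1}(\ell e)$, the normal line is $\R e$. Hence \eqref{eq:segment} is strict whenever $\langle\xi,e\rangle>0$ and $\xi\notin\R e$, and therefore
\[
\int wu_f\,d\xi>|\Sph^k|\Lambda_m\ell.
\]

For a unit normal $\nu\neq\pm e$ at $p$, the restriction of $Q_0(\nu)$ to $T_p=\nu^\perp$ is $(B/k)Q_x$ with $x=ky\in[0,1]$. Lemma~\ref{lem:algebra} gives $\tr(Q_0\cof A^\nu)\leq(\tr A^\nu/k)_+^k$ whenever $(p,\nu)\in S_f$. This also holds trivially for $\nu=\pm e$. Summing over the two unit normals, and using Theorem~\ref{thm:hessian} and approximation, we get
\[
\int wu_f\,d\xi\leq\Bigl(\frac mk\Bigr)^k\int_\Sigma|\mathbf H_f|^k\,d\mu_f.
\]
The last two displays prove the inequality.

\emph{Step 3: The spindle.}
For $|\varphi|<\varphi_0$, set
\[
r(\varphi)\coloneqq\exp\Bigl(-\int_0^\varphi\frac{\tan\psi}{ky(\psi)}\,d\psi\Bigr),\qquad
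z(\varphi)\coloneqq\int_0^\varphi\frac{r(\psi)}{ky(\psi)}\,d\psi.
\]
By Lemma~\ref{lem:ode}(i), $r\to0$ as $\varphi\to\pm\varphi_0$. Since $z'=-r'\cot\varphi$, the function $z$ tends to finite limits $\pm z_0$.

Rotate this profile about $\R e$, with $r$ the distance to the axis and $z$ the height. We obtain a convex hypersurface $X$ with conical tips at $\pm z_0e$. Its outward normal has latitude $\varphi$. Its principal radii are $r_2=r/c$, with multiplicity $k$, and $r_1=r_2/(ky)$. Its support function $u=rc+zs$ satisfies
\[
u'=zc-rs,\qquad u''+u=r_1,\qquad u-u'\tan\varphi=r_2.
\]
Moreover,
\[
\Bigl(\frac1{kr_1}+\frac1{r_2}\Bigr)^kr_1r_2^k=(1+y)^kr_1=ar_1+Br_2.
\]
As $\varphi\to\pm\varphi_0$, we have $J[u]\to\pm z_0\Lambda_m$, because $r\to0$ and $J[s]\equiv\Lambda_m$ on $(-\varphi_0,\varphi_0)$. Thus \eqref{eq:green} with $w_0=0$ yields
\[
\int_X|\mathbf H|^k\,d\HH^m=C_m\int_{-\varphi_0}^{\varphi_0}(ar_1+Br_2)c^k\,d\varphi=\Lambda_mC_m\cdot2z_0.
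\]

Finally, replace the two parts of $X$ with $|\varphi|>\varphi_1$ by tangent spherical caps of radius $r_2(\varphi_1)$. The result is a convex $C^{1,1}$ hypersurface of diameter at least $2z(\varphi_1)$. The caps have total energy at most $|\Sph^m|\,r_2(\varphi_1)$, which tends to zero as $\varphi_1\uparrow\varphi_0$. Smooth approximation in $C^1\cap W^{2,k}$ changes the energy and the diameter arbitrarily little. Hence the constant $\Lambda_mC_m$ cannot be increased.
\end{proof}

\begin{AI}
This manuscript was written by an AI system, Claude. It has not been checked by a human referee.
\end{AI}

\end{document}
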